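# The Divergence of All Subsequences of Diagonal Padé Approximants

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $n$th diagonal Padé approximant of a function $f$ holomorphic at $0$ is the rational function $A/B$ with $\deg A,\deg B\le n$ and $Bf-A=O(z^{2n+1})$. Baker, Gammel and Wills conjectured that if $f$ is meromorphic in the unit disc, then a subsequence of these approximants converges locally uniformly away from the poles. Lubinsky refuted this, leaving open the version that asks only for convergence in capacity. We refute that version too, with an explicit bounded holomorphic function. We also determine all domains $\Omega$ in which every holomorphic function has a subsequence of diagonal approximants converging in capacity, or in measure: they are those whose complement has capacity zero. Thus the hypothesis of the Nuttall–Pommerenke theorem on the singular set cannot be relaxed by passing to subsequences.

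## 1 Introduction

Let $f$ be holomorphic near $0$, and let $n',n\ge0$ be integers. There are polynomials $A$ and $B\neq0$ with
$$\deg A\le n',\qquad \deg B\le n,\qquad B(z)f(z)-A(z)=O(z^{n'+n+1}).\tag{1}$$
The quotient $[n'/n]_f=A/B$ does not depend on their choice and is called a *Padé approximant* of $f$. The *diagonal* approximants $[n/n]_f$ are the convergents of the continued fraction of $f$, and are a standard tool for numerical analytic continuation.

They may have poles where $f$ has none. Even for entire $f$ they may be unbounded at every point other than $0$ [Wal74]. One therefore either passes to a subsequence or disregards small exceptional sets. Below, $\operatorname{cap}$ denotes logarithmic capacity, and a set of capacity zero is called *polar*.

**Definition 1.** Rational functions $\pi_n$ converge to $f$ *in capacity* in a domain $\Omega$ if
$$\operatorname{cap}\{z\in K:|\pi_n(z)-f(z)|\ge\delta\}\to0$$
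for every compact $K\subset\Omega$ and every $\delta>0$. Convergence *in measure* is defined in the same way with area in place of capacity.

Disregarding small sets works when $f$ has few singularities. By the theorem of Nuttall and Pommerenke [Nut70, Pom73], if $\mathbb C\setminus\Omega$ is polar and $f$ is meromorphic in $\Omega$ and holomorphic at $0\in\Omega$, then $[n/n]_f\to f$ in capacity in $\Omega$. Lubinsky [Lub83] and Rakhmanov [Rak80] showed that this conclusion fails for functions holomorphic only in a disc.

Passing to a subsequence was proposed by Baker, Gammel and Wills [BGW61]. They conjectured that for $f$ meromorphic in the unit disc $\mathbb D$, some subsequence converges locally uniformly off the poles of $f$. Lubinsky [Lub03] disproved this with the Rogers–Ramanujan continued fraction, and Buslaev [Bus02] gave a holomorphic counterexample. These examples leave open the statement that allows both relaxations at once; see Stahl [Sta97a] and Lubinsky [Lub14].

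**Conjecture 2** (Baker–Gammel–Wills conjecture in capacity). *If $f$ is meromorphic in $\mathbb D$ and holomorphic at $0$, then a subsequence of $\{[n/n]_f\}$ converges to $f$ in capacity in $\mathbb D$.*

Our first contribution is to disprove this conjecture, and its analogue in every domain with non-polar complement (Theorem 4). For the function we construct, *every* approximant of large degree on or near the diagonal is exponentially large on a set whose area is bounded below. This determines the domains in which a convergent subsequence always exists (Corollary 3).

Our second contribution is a counterexample in the disc given by an explicit series with rational coefficients (Theorem 6).

A weaker question asks for convergence only in some neighbourhood of $0$, which may depend on $f$ [Lub14]. Our sets of divergence lie near the boundary of the domain, and we do not settle that question.

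#### Related work

The closest results are those of Lubinsky [Lub83] and Rakhmanov [Rak80]. The latter shows that convergence of the *whole* diagonal, for all functions holomorphic in $\Omega$, forces the complement of $\Omega$ to be polar. From this line of work and [Wal74] we take the device of letting the Taylor series imitate, for a while, a rational function with unwanted poles. That device produces bad approximants along a sparse sequence of degrees. The new difficulty is to control all the degrees in between. We move poles by the classical interpolation method of Runge and Walsh.

On the positive side, Stahl [Sta97b] proved convergence in capacity, in an extremal domain, for multivalued functions with a polar set of singularities.

Our treatment of the intermediate degrees resembles an idea that Hagihara and Kawamura [HK25] used for second-order holonomic sequences. We explain this in Section 2.1.1.

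## 2 Results

Throughout this section, $\Omega\subseteq\mathbb C$ is a domain containing $0$.

### 2.1 Domains that guarantee a convergent subsequence

We first state the classification that follows from our main theorem.

**Corollary 3.** *The following are equivalent.*

1. *$\mathbb C\setminus\Omega$ is polar.*
2. *For every $f$ holomorphic in $\Omega$, the sequence $\{[n/n]_f\}$ converges to $f$ in capacity in $\Omega$.*
3. *For every such $f$, some subsequence converges to $f$ in capacity in $\Omega$.*
4. *For every such $f$, some subsequence converges to $f$ in measure in $\Omega$.*

The main theorem shows how strongly (4) fails when (1) does.

**Theorem 4.** *Suppose that $\mathbb C\setminus\Omega$ is not polar. Then there are a function $f$ holomorphic in $\Omega$, a compact set $K\subset\Omega$ and constants $c,\varepsilon>0$ such that*
$$\operatorname{area}\bigl\{z\in K:\ |[n'/n]_f(z)|\ge e^{cn}\bigr\}\ge c\tag{2}$$
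*for all sufficiently large $n$ and all $n'$ with $|n'-n|\le\varepsilon n$.*

By (2), every subsequence of the diagonal is unbounded at each point of some set of area at least $c$. So no subsequence converges almost everywhere either.

**Example 5.** Theorem 4 applies to $\mathbb D$, to the slit plane $\mathbb C\setminus[1,\infty)$, and to the complement of the middle-thirds Cantor set in $[1,2]$. In the last case $f$ is single-valued and its finite singularities lie in a set of length zero.

#### 2.1.1 Connection to continued fractions

The numerators and denominators of the convergents of a continued fraction satisfy a second-order recurrence. Hagihara and Kawamura [HK25] replace such a recurrence by a relation between distant terms, whose coefficients they call generalized canonical numerators and denominators. They normalize it so that the difference of two distant terms is a *single term times a coefficient*. The size of this coefficient then governs the convergence of subsequences.

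We use a similar relation for three convergents $r$, $\pi$, $r+\nu$ at unequal distances, where we prescribe the outer two and $\pi$ is unknown. Lemma 8 gives the single-term relation
$$\pi-r=\frac{\nu}{1+X},\qquad X=\frac{D_2}{D_1T}.$$
Here $T$ is a polynomial of our choice. The cross-determinants $D_1,D_2$ play the role of the generalized canonical denominators. We cannot compute them, but we can make their degrees much smaller than $\deg T$, and this suffices to bound the coefficient $1/(1+X)$. No theorem of [HK25] is needed below.

### 2.2 An explicit function in the disc

**Theorem 6.** *Let $\Lambda$ be a sufficiently large integer. For $k\ge1$ put $m_k=\Lambda^{2k-1}$ and*
$$F_k(\zeta)=\Bigl(\frac{\zeta^{\Lambda}}{8\Lambda^4}\Bigr)^{m_k}\sum_{0\le j<(\Lambda^4-\Lambda)m_k}\binom{m_k+j-1}{j}\zeta^j .$$
*Then*
$$f(z)=\sum_{k\ge1}F_k\Bigl(\frac{(-1)^kz}{2-(-1)^kz}\Bigr)$$
*is holomorphic in a neighbourhood of $\overline{\mathbb D}$, has rational Taylor coefficients, and satisfies $|f|\le1$ on $\overline{\mathbb D}$. The conclusion of Theorem 4 holds for this $f$ with $\Omega=\mathbb D$.*

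## 3 Proof of the Main Results

Section 3.1 states four lemmas and derives Theorem 4 from them. The lemmas are proved in Section 3.2.

We write $\Delta(a,s)$ for the open disc of centre $a$ and radius $s$, and $\overline\Delta(a,s)$ for its closure. The degree of a rational function is the larger of the degrees of its reduced numerator and denominator. For a compactly supported probability measure $\mu$, let
$$U^\mu(b)=\int\log\frac1{|w-b|}\,d\mu(w).$$
We use the following standard facts; for (P1)–(P3) see [Ran95, Chapters 3 and 5].

- **(P1)** A non-polar compact set $E$ has an equilibrium measure $\omega_E$, supported on $\partial E$. The function $g_E=\log(1/\operatorname{cap}E)-U^{\omega_E}$ is upper semicontinuous and non-negative on $\mathbb C$. It vanishes on $E$ outside a polar Borel set.
- **(P2)** If $U^\mu$ is bounded above, then $\mu$ vanishes on polar Borel sets.
- **(P3)** A compact set $E\subseteq\overline\Delta(a,s)$ satisfies $\operatorname{cap}E\le s$ and $\operatorname{area}E\le\pi(\operatorname{cap}E)^2$.
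- **(P4)** There are monic polynomials $p_j$ of degree $j$, with zeros in $\operatorname{supp}\mu$, such that $j^{-1}\log|p_j|\to-U^\mu$ locally uniformly on $\mathbb C\setminus\operatorname{supp}\mu$. This follows by approximating $\mu$ weakly by averages of $j$ point masses.

### 3.1 Proof of Theorem 4

We move the point of expansion to infinity by putting $w=1/z$.

**Definition 7.**

1. Let $f$ be holomorphic at $\infty$. An *$\varepsilon$-approximant of order $n$* of $f$ is a quotient $A/B$ of polynomials of degree at most $n$, with $B\ne0$ and $Bf-A=O(|w|^{\varepsilon n-n-1})$ as $w\to\infty$.
2. Let $\sigma\in\{1,-1\}$. A rational function is *of type $(d,J,\sigma)$* if it equals $u/T$, where $u$ is rational of degree at most $d$ and finite at $\infty$, and $T$ is a polynomial of degree $J$ with all zeros in $\overline\Delta(\sigma,\frac12)$.
3. Let $\kappa\ge0$. A compactly supported probability measure $\mu$ is *$\kappa$-regular* if it has a bounded density with respect to area and $U^\mu\le\kappa$ on $\mathbb C$.

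Multiplying (1) by $w^{\max(n,n')}$ shows that if $|n'-n|\le\varepsilon n$, then $[n'/n]_f$ becomes an $\varepsilon$-approximant of order $\max(n,n')$. The notion of an $\varepsilon$-approximant is invariant under affine changes of $w$. A function of type $(d,J,\sigma)$ has degree at most $d+J$ and is $O(w^{-J})$ at $\infty$.

The construction uses two sites, near $1$ and near $-1$. At each step we either add a rational function that is very large at one site, or cancel the poles of one added earlier. The first two lemmas show that such a step hardly affects the approximants at the *other* site, whatever their order.

**Lemma 8.** *Let $r$ and $u$ be rational functions of degree at most $d$, let $T$ be a polynomial of degree $J$, and put $\nu=u/T$. Let $n\ge3d$. Suppose that polynomials $A$ and $B\neq0$ of degree at most $n$ satisfy*
$$B\cdot(r+\nu)-A=O(w^{d-n-1})\qquad(w\to\infty).$$
*Then either $A/B\in\{r,\,r+\nu\}$, or there are non-zero polynomials $D_1,D_2$ with $\deg D_1+\deg D_2\le5d$ such that*
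$$\frac AB-r=\frac{\nu}{1+X},\qquad X=\frac{D_2}{D_1T}.\tag{3}$$

**Lemma 9.** *There is an absolute constant $C_0$ with the following property. Let $\mu$ be a $\kappa$-regular measure on $\overline\Delta(-\sigma,\frac12)$ with density at most $M$. Let $T$ be a polynomial of degree $J$ with all zeros in $\overline\Delta(\sigma,\frac12)$. Let $D_1,D_2$ be non-zero polynomials with $\deg D_1+\deg D_2\le N$, where $1\le N\le J/60$. Then $X=D_2/(D_1T)$ satisfies*
$$\mu\bigl\{|1+X|<2^{-J}\bigr\}\le C_0(1+\kappa)\frac NJ+2\pi MJ\Bigl(\frac e4\Bigr)^J .$$

The next lemma schedules the steps so that, whenever we work at one site, a large term is present at the other.

**Lemma 10.** *There is an absolute constant $C_1$ with the following property. Let $G$ be a domain of the sphere containing $\infty$. For $\sigma=\pm1$, let $L_\sigma\subset G\cap\overline\Delta(\sigma,\frac12)$ be a compact set carrying a $\kappa$-regular measure $\mu_\sigma$. Let $\ell\ge1$ and $\Lambda\ge C_1(1+\kappa)$ be integers, and put*
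$$J_i=\ell\Lambda^i,\qquad m_k=J_{2k-1},\qquad\sigma_k=(-1)^k .$$
*Suppose that rational functions $S_k,R_k$, given for $k\ge k_0\ge1$, satisfy the following.*

- *(a) $S_k$ is of type $(m_k,J_{2k},\sigma_k)$ and $R_k$ is of type $(m_k,J_{2k+3},\sigma_k)$.*
- *(b) $|S_k|\ge e^{m_k/2}$ on $L_{\sigma_k}$.*
- *(c) $|S_k|\le2^{-J_{2k}}$ and $|R_k|\le2^{-J_{2k+3}}$ on $L_{-\sigma_k}$.*
- *(d) Each $S_k-R_k$ is holomorphic in $G$, and $\sum_k\sup_Z|S_k-R_k|<\infty$ for every compact $Z\subset G$.*

*Put $f=\sum_{k\ge k_0}(S_k-R_k)$ and $\varepsilon=1/(3\Lambda)$. Then there is $c>0$ such that, for all large $n$, every $\varepsilon$-approximant of order $n$ of $f$ has modulus at least $e^{cn}$ on a subset of $L_1\cup L_{-1}$ of area at least $c$.*

To meet (d), we will place $L_\sigma$ where a Green function is smaller than a number $\eta$ that depends on $\Lambda$. Since $\Lambda$ depends on $\kappa$, we need $\kappa$ to be independent of $\eta$. The last lemma provides this.

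**Lemma 11.** *Let $G\ni\infty$ be a domain of the sphere whose complement $E$ is not polar. After an affine change of variable, the following hold.*

1. *The sets $E_\sigma=E\cap\overline\Delta(\sigma,\frac14)$, $\sigma=\pm1$, are not polar.*
2. *There is $a\ge0$ such that, for each $\sigma$ and every $\eta>0$, the open set*
$$O_\sigma(\eta)=G\cap\Delta(\sigma,\tfrac14)\cap\{g_{E_\sigma}<\eta\}$$
*contains the compact support of a probability measure $\lambda_\sigma$ with $U^{\lambda_\sigma}\le a$ on $\mathbb C$.*

*Proof of Theorem 4.* Let $G$ be the image of $\Omega$ under $w=1/z$, normalized as in Lemma 11, and let $E$ be its complement. It suffices to satisfy the hypotheses of Lemma 10. Indeed, the change of variable distorts area by a bounded factor on the compact set $L_1\cup L_{-1}\subset G\setminus\{\infty\}$.

Choose, in this order,
$$\kappa=a+4,\qquad\text{an integer }\Lambda\ge C_1(1+\kappa),\qquad\eta=\frac1{8\Lambda^4},$$
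and then $\lambda_\sigma$ as in Lemma 11. Let $V_\sigma$ be a finite union of open discs with $\operatorname{supp}\lambda_\sigma\subset V_\sigma$ and $\overline{V_\sigma}\subset O_\sigma(\eta)$.

*The sets $L_\sigma$.* By (P4), for some large $\ell$ and both signs $\sigma$, there is a monic polynomial $p_\sigma$ of degree $\ell$ with zeros in $\operatorname{supp}\lambda_\sigma$ such that $|p_\sigma|\ge e^{-(a+1)\ell}$ outside $V_\sigma$. (At distance at least $1$ from the support this bound is automatic.) Put $q_\sigma=e^{(a+2)\ell}p_\sigma$, so that
$$|q_\sigma|\ge e^{\ell}\quad\text{on }\mathbb C\setminus V_\sigma.\tag{4}$$
Hence the compact set $L_\sigma=\{|q_\sigma|\le e^{-\ell}\}$ lies in $V_\sigma$.

Define $\mu_\sigma$ by choosing $y$ uniformly in $\overline\Delta(0,e^{-\ell})$ and then choosing uniformly one of the $\ell$ solutions of $q_\sigma(w)=y$. Its density on $L_\sigma$ is $|q_\sigma'|^2e^{2\ell}/(\pi\ell)$, which is bounded. For every $b$ we have
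$$\prod_{q_\sigma(w)=y}|b-w|=e^{-(a+2)\ell}|q_\sigma(b)-y|.$$
The mean of $\log|y_0-y|$ over $y$ in a disc of radius $s$ is at least $\log s-\frac12$, for every $y_0$. Therefore $U^{\mu_\sigma}(b)\le(a+2)+(\ell+\frac12)/\ell\le\kappa$, and $\mu_\sigma$ is $\kappa$-regular.

*The functions $S_k$ and $R_k$.* Apply (P4) to $\omega_{E_\sigma}$. We obtain polynomials $T_{\sigma,J}$ of degree $J$, with zeros in $E_\sigma$ and leading coefficient $(\operatorname{cap}E_\sigma)^{-J}$, such that
$$J^{-1}\log|T_{\sigma,J}|\to g_{E_\sigma}\ge0\quad\text{locally uniformly on }G\setminus\{\infty\}.\tag{5}$$
Fix a large $k$. Abbreviate $\sigma=\sigma_k$, $m=m_k$, $T=T_{\sigma,\Lambda m}$ and $\widetilde T=T_{\sigma,\Lambda^4m}$. Note that $\Lambda m=J_{2k}$, $\Lambda^4m=J_{2k+3}$ and $\ell\mid m$. Put
$$S_k=\frac1{q_\sigma^{m/\ell}\,T},\qquad R_k=\frac{u_k}{\widetilde T},$$
where $u_k$ is the sum of the principal parts of $\widetilde TS_k$ at the zeros of $q_\sigma$. The function $u_k$ has degree at most $m$ and vanishes at $\infty$, so (a) holds.

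Since $0\le g_{E_\sigma}<\eta$ on $\overline{V_\sigma}$ and $\eta\Lambda^4m=m/8$, it follows from (5) that for large $k$
$$e^{-m/8}\le|T|,\,|\widetilde T|\le e^{m/8}\quad\text{on }\overline{V_\sigma}.\tag{6}$$
Thus $|S_k|\ge e^{7m/8}$ on $L_\sigma$, which gives (b).

For $w\notin\overline{V_\sigma}$, the residue theorem together with (4) and (6) gives
$$|u_k(w)|=\left|\frac1{2\pi i}\int_{\partial V_\sigma}\frac{\widetilde T(t)S_k(t)}{w-t}\,dt\right|\le\frac{Ce^{-3m/4}}{\operatorname{dist}(w,V_\sigma)},\tag{7}$$
with $C$ independent of $k$. The points of $L_{-\sigma}$ are at distance at least $\frac32$ from $E_\sigma$ and from $V_\sigma$, and $\operatorname{cap}E_\sigma\le\frac14$ by (P3). So $|T_{\sigma,J}|\ge6^J$ on $L_{-\sigma}$. With (4) and (7), this gives (c) for large $k$.

The function $S_k-R_k=(\widetilde TS_k-u_k)/\widetilde T$ has no pole at the zeros of $q_\sigma$ and vanishes at $\infty$. Its poles therefore lie in $E$, and it is holomorphic in $G$. Take any $s>0$ smaller than the distance from $E$ to $\overline{V_1}\cup\overline{V_{-1}}$. On the compact set $\{w:\operatorname{dist}(w,E)=s\}$, (5) gives $|T|,|\widetilde T|\ge e^{-m/8}$ once $k$ is large in terms of $s$. By (4) and (7), on that set
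$$|S_k-R_k|\le C_se^{-5m_k/8}.$$
By the maximum principle, the same bound holds on $\{\operatorname{dist}(w,E)>s\}\cup\{\infty\}$. Every compact subset of $G$ lies in such a set, so (d) holds. ∎

### 3.2 Proof of the lemmas

*Proof of Lemma 8.* Write $r=P/Q$ and $u=P_1/Q_1$ with all four polynomials of degree at most $d$. Define polynomials
$$D_1=Q_1(AQ-BP),\qquad D_2=BQP_1-TD_1 .$$
Direct substitution gives
$$D_1=BQQ_1\Bigl(\frac AB-r\Bigr),\qquad D_2=QQ_1T\,\bigl(B\cdot(r+\nu)-A\bigr).\tag{8}$$
If $D_1=0$, then $A/B=r$. If $D_2=0$, then $A/B=r+\nu$. Suppose that both are non-zero. By (8) and the hypothesis,
$$\deg D_2\le J+3d-n-1<J .$$
In the identity $TD_1+D_2=BQP_1$, the first term thus has larger degree than the second. Hence $J+\deg D_1\le n+2d$. Adding the two bounds gives $\deg D_1+\deg D_2<5d$. Finally,
$$\frac{A/B-r}{\nu}=\frac{TD_1}{BQP_1}=\frac{TD_1}{TD_1+D_2}=\frac1{1+X}.\qquad∎$$

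*Proof of Lemma 9.* By symmetry we may take $\sigma=1$. Put $\Delta=\Delta(-1,1)$ and $\Delta_0=\overline\Delta(-1,\frac12)$. We show that the logarithmic derivative of $X$ is rarely small, so that $X$ cannot stay near $-1$.

Let $a_1,\dots,a_{N'}$ be the zeros of $D_1D_2$ with multiplicity, so $N'\le N$. Then
$$Y:=\frac{X'}X=\sum_{j=1}^{N'}\frac{\pm1}{w-a_j}-\frac{T'}T .$$
Let $t$ be a zero of $T$. For $w\in\overline\Delta$ we have $|t-w|\ge\frac12$. For $w\in\Delta_0$ we have $t-w\in\overline\Delta(2,1)$, and so $\operatorname{Re}\frac1{t-w}\ge\frac13$. Hence
$$|T'/T|\le2J\ \text{ on }\overline\Delta,\qquad|T'/T|\ge J/3\ \text{ on }\Delta_0 .$$
Put $\phi_j(w)=(w-a_j)/(2+|a_j|)$ and $W=Y\prod_j\phi_j$. We have $|\phi_j|\le1$ on $\overline\Delta$. The function $W$ is holomorphic near $\overline\Delta$, and on $\overline\Delta$ it satisfies
$$|W|\le|Y|,\qquad|W|\le N/2+2J\le3J.$$

We first find one point at which $W$ is not small. The mean of $1/|w-a_j|$ over $\Delta_0$ is at most $4$. So the mean of $1/|\phi_j|$ over $\Delta_0$ is at most $20$ if $|a_j|\le3$. If $|a_j|>3$, then $1/|\phi_j|\le10/3$ throughout $\Delta_0$. Consequently some $w_0\in\Delta_0$ satisfies $\sum_j1/|\phi_j(w_0)|\le20N'$. The inequality of arithmetic and geometric means gives $\prod_j|\phi_j(w_0)|\ge20^{-N}$. Also $\sum_j1/|w_0-a_j|\le10N$, so $|Y(w_0)|\ge J/3-10N\ge J/6$. Thus $h=\log(3J/|W|)$ satisfies
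$$h\ge0\ \text{ on }\overline\Delta,\qquad h(w_0)\le\log18+N\log20\le6N.$$

Next we claim that, with an absolute constant $C$,
$$\int h\,d\mu\le C(1+\kappa)\,h(w_0).\tag{9}$$
Let $\gamma$ be the Green function of $\Delta$. Then $h=h_0+\sum_b\gamma(\cdot,b)$, where $b$ runs over the finitely many zeros of $W$ in $\Delta$, with multiplicity. The function $h_0$ is harmonic, and it is non-negative by the minimum principle. It suffices to prove (9) for each summand.

- The function $h_0$, and each $\gamma(\cdot,b)$ with $|b+1|\ge\frac34$, is non-negative and harmonic in $\Delta(-1,\frac34)$. For these, (9) follows from Harnack's inequality.
- If $|b+1|<\frac34$, then $\gamma(w_0,b)$ is bounded below by a positive absolute constant. Moreover $\gamma(w,b)\le\log(2/|w-b|)$, so $\int\gamma(w,b)\,d\mu(w)\le\kappa+\log2$.

This proves (9). By Markov's inequality,
$$\mu\{h>J/2\}\le12C(1+\kappa)N/J.$$

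It remains to treat $Z=\{w\in\Delta_0:h(w)\le J/2,\ |1+X(w)|<2^{-J}\}$. On $Z$ we have
$$|X'|=|X||Y|\ge\tfrac12|W|\ge e^{-J/2}.$$
The function $X$ is non-constant and has degree at most $J+N\le2J$, so it takes each value at most $2J$ times. By the change of variables formula,
$$e^{-J}\operatorname{area}Z\le\int_Z|X'|^2\,d\mathrm{area}\le2J\cdot\pi4^{-J}.$$
Hence $\mu(Z)\le2\pi MJ(e/4)^J$, and the lemma holds with $C_0=12C$. ∎

*Proof of Lemma 10.* Take $C_1=\max(600,40C_0)$. For $k\ge k_0$ put $\nu_{2k}=S_k$ and $\nu_{2k+3}=-R_k$. Let all other $\nu_i$ be $0$, and put $r_i=\sum_{j<i}\nu_j$.

By (a), $\nu_j=O(w^{-J_j})$ at $\infty$. The series for $f$ converges uniformly near $\infty$, so comparing Laurent coefficients gives
$$f=r_i+\nu_i+O(w^{-J_{i+1}}).\tag{10}$$
Also $\deg\nu_j\le J_j+J_{j-1}$, and therefore
$$\deg r_i\le\frac{\Lambda+1}{\Lambda-1}J_{i-1}\le2J_{i-1}.$$

Let $A/B$ be an $\varepsilon$-approximant of large order $n$. Define $i$ by $6J_{i-1}\le n<6J_i$, and define $k$ by $i\in\{2k+1,2k+2\}$. Put $d=2J_{i-1}$ and $J=J_i$. Then $n\ge3d$, $\varepsilon n<d$ and $2n+1\le J_{i+1}$. So (10) gives
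$$B\cdot(r_i+\nu_i)-A=O(w^{d-n-1}).$$
The function $\nu_i$ is $-R_{k-1}$ or $S_{k+1}$. In both cases it is of type $(d,J,-\sigma_k)$ by (a), and $|\nu_i|\le2^{-J}$ on $L_{\sigma_k}$ by (c).

We claim that
$$|A/B-r_i|\le1\quad\text{on a subset of }L_{\sigma_k}\text{ of }\mu_{\sigma_k}\text{-measure at least }\tfrac12.\tag{11}$$
Apply Lemma 8. If $A/B$ is $r_i$ or $r_i+\nu_i$, the claim is clear. Otherwise (3) holds, and the inequality in (11) is true wherever $|1+X|\ge2^{-J}$. We use Lemma 9 with $N=5d=10J/\Lambda\le J/60$. The first term of its bound is at most $\frac14$ by the choice of $C_1$. The second is at most $\frac14$ for large $n$, because the two measures $\mu_{\pm1}$ are fixed. This proves (11).

Finally,
$$r_{2k+1}=S_k+S_{k-1}+\sum_{j\le k-2}(S_j-R_j),\qquad r_{2k+2}=S_k+\sum_{j\le k-1}(S_j-R_j).$$
By (b), (c) and (d), we have $|r_i|\ge e^{m_k/2}-C$ on $L_{\sigma_k}$, with $C$ independent of $n$. Moreover $m_k\ge J_{i-3}>n/(6\Lambda^3)$. Hence, for large $n$, we have $|A/B|\ge e^{n/(13\Lambda^3)}$ on the set in (11). That set has area at least $1/(2M)$, where $M$ bounds the densities of $\mu_{\pm1}$. ∎

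*Proof of Lemma 11.* Let $\omega_j$ be the equilibrium measure of $\{w:\operatorname{dist}(w,E)\le1/j\}$. By (P1) its support is disjoint from $E$, hence contained in $G$, and $U^{\omega_j}\le\log(1/\operatorname{cap}E)$ on $\mathbb C$. After passing to a subsequence, $\omega_j$ converges weakly to a probability measure $\omega$ on $E$. The logarithmic kernel is lower semicontinuous, so $U^\omega$ obeys the same bound. By (P2), $\omega$ vanishes on polar Borel sets. In particular its support contains two distinct points.

Send these points to $\pm1$ by an affine map, and keep the same names for the transported sets and measures. There is still a constant $a_0\ge0$ with $U^{\omega_j}\le a_0$ for all $j$. Put
$$p=\min_{\sigma=\pm1}\omega\bigl(\Delta(\sigma,\tfrac14)\bigr)>0.$$
Then $\omega(E_\sigma)\ge p$, which proves the first assertion.

Fix $\sigma$ and $\eta>0$. By (P1), the set $O=\Delta(\sigma,\frac14)\cap\{g_{E_\sigma}<\eta\}$ is open, and it contains $E\cap\Delta(\sigma,\frac14)$ apart from a polar Borel set. Hence $\omega(O)\ge p$, and weak convergence gives $\omega_j(O)>p/2$ for some $j$. Choose a compact set $F\subset O\cap\operatorname{supp}\omega_j$ with $\omega_j(F)\ge p/2$, and let $\lambda_\sigma$ be the normalized restriction of $\omega_j$ to $F$. Its support lies in $O_\sigma(\eta)$.

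Let $s$ be $1$ plus the diameter of the union of the supports of all the $\omega_j$. If $\operatorname{dist}(b,F)\ge1$, then $U^{\lambda_\sigma}(b)\le0$. Otherwise $\log(s/|w-b|)\ge0$ on $\operatorname{supp}\omega_j$, and so
$$U^{\lambda_\sigma}(b)\le\frac2p\int\log\frac s{|w-b|}\,d\omega_j(w)\le\frac2p(\log s+a_0).$$
We take the right-hand side as $a$. It does not depend on $\eta$. ∎

## 4 Proof of the Other Results

### 4.1 Proof of Corollary 3

The implication (1)⇒(2) is the Nuttall–Pommerenke theorem stated in Section 1, and (2)⇒(3) is trivial. The inequality between area and capacity in (P3) gives (3)⇒(4).

If (1) fails, take $f$, $K$ and $c$ from Theorem 4. Since $f$ is bounded on $K$, the set $\{z\in K:|[n/n]_f(z)-f(z)|\ge1\}$ has area at least $c$ for all large $n$. So (4) fails. ∎

### 4.2 Proof of Theorem 6

Put $\rho=1/(8\Lambda^4)$ and $H(\zeta)=\rho\zeta^\Lambda/(1-\zeta)$. We apply Lemma 10 with $G=\{|w|>1\}\cup\{\infty\}$, $\ell=k_0=1$, and
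$$L_\sigma=\overline\Delta\bigl(\sigma(1+\rho/16),\ \rho/32\bigr).$$
Normalized area on $L_\sigma$ is $\kappa$-regular with $\kappa=\log(32/\rho)+\frac12=O(\log\Lambda)$. So $\Lambda\ge C_1(1+\kappa)$ when $\Lambda$ is large.

Fix $k$. Write $m=m_k$, $\sigma=\sigma_k$, $J=\Lambda^4m$ and
$$\zeta=\frac1{2\sigma w-1}=\frac{\sigma z}{2-\sigma z}.$$
Expand $H(\zeta)^m=\sum_jc_j\zeta^j$, where $c_j\ge0$. Then $F_k(\zeta)=\sum_{j<J}c_j\zeta^j$. Put
$$S_k=H(\zeta)^m,\qquad R_k=S_k-F_k(\zeta).$$
The function $(1-\zeta)^mR_k$ is a polynomial in $\zeta$ of degree less than $J+m$, and it is divisible by $\zeta^J$. So $\zeta^{-J}R_k$ has degree at most $m$ and is finite at $\zeta=0$. The same is true of $\zeta^{-\Lambda m}S_k$. Since $1/\zeta=2\sigma w-1$ vanishes at $w=\sigma/2$, this proves (a).

On $L_\sigma$ we have $|1-\zeta|\le2|\sigma w-1|\le\rho/4$. Hence $|H(\zeta)|\ge4(1-\rho/4)^\Lambda\ge2$, which proves (b).

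Let $x=1-\Lambda^{-4}$. Then $H(x)\le\frac18$ and $x^{-\Lambda^4}\le4$, so $\sum_jc_jx^{j-J}\le2^{-m}$. Since $\frac12\le x<1$, it follows that
$$\sum_{j<J}c_j\le2^{-m},\qquad\sum_{j\ge J}c_j2^{-j}\le2^{-J}.\tag{12}$$
On $L_{-\sigma}$ we have $|\zeta|\le\frac12$, and hence $|H(\zeta)|\le2^{-\Lambda}$. With the second bound in (12), this proves (c). On $\overline G$ we have $|\zeta|\le1$, so the first bound gives $|S_k-R_k|\le2^{-m_k}$. This proves (d), and also $|f|\le1$ on $\overline{\mathbb D}$. Lemma 10 now yields (2).

The first bound in (12) also gives $|F_k(\zeta)|\le(|\zeta|^{\Lambda^4}/2)^{m_k}$ for $|\zeta|\ge1$. Hence the series for $f$ converges uniformly in a neighbourhood of $\overline{\mathbb D}$. Each Taylor coefficient of $f$ receives contributions from only finitely many $k$, so it is rational. ∎
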